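\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{lemma}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\renewcommand{\H}{\mathcal H}
\newcommand{\bfH}{\mathbf H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}

\begin{document}

\title{The compressible Euler equations in a physical vacuum: the sharp well-posedness threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exact range of weighted Sobolev spaces $\bfH^{2k}$ in which the compressible Euler equations with a physical vacuum boundary are locally well-posed. Ifrim and Tataru proved well-posedness for $2k>2k_0+1$, where $k_0$ is the scaling exponent. We show that in one space dimension the problem is well-posed all the way down to scaling, for every $k>k_0$. In every higher dimension we show that it is ill-posed for $2k_0<2k\le 2k_0+1$, endpoint included. Both results hold for all adiabatic exponents.
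\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this article is the motion of a polytropic gas surrounded by vacuum. The gas fills a bounded region $\Omega_t\subset\R^d$ with free boundary $\Gamma_t$, and its density $\rho$ and velocity $v$ obey
\[
\rho_t+\nabla\cdot(\rho v)=0,\qquad \rho(v_t+v\cdot\nabla v)+\nabla\rho^{\kappa+1}=0,\qquad \kappa>0 .
\]
One speaks of a \emph{physical vacuum} when the square of the sound speed is comparable to the distance to $\Gamma_t$.

Ifrim and Tataru \cite{IT} developed the Eulerian scale of Sobolev spaces for this problem, and proved local well-posedness at more than one derivative above scaling. This leaves a gap of one derivative. Our aim is to settle what happens in the whole gap. The answer depends on the dimension:
\begin{enumerate}[label=\alph*)]
\item For $d=1$ the threshold can be \emph{lowered by a full derivative}, to scaling.
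\item For $d\ge2$ it \emph{cannot be lowered at all}, and the endpoint fails as well. The obstruction comes from vortices close to the free boundary.
\end{enumerate}

\subsection{The good variables}
As in \cite{IT}, we replace the density by $r=\frac{\kappa+1}{\kappa}\rho^\kappa$, which vanishes simply on $\Gamma_t$. With $D_t=\partial_t+v\cdot\nabla$ the equations read
\begin{equation}\label{euler}
D_tr+\kappa r\,\nabla\cdot v=0,\qquad D_tv+\nabla r=0\qquad\text{in }\Omega_t=\{r>0\}.
\end{equation}
Throughout we write $b=1/\kappa$, and we renormalize the density as $\rho=r^b$.

\subsection{Function spaces and scaling}
For pairs $f=(p,q)$ defined in $\Omega$ and integer $N$ set
\[
\|f\|_{\H}^2=\int_\Omega r^{b-1}(p^2+\kappa r|q|^2)\,dx,\qquad
\|f\|_{\H^{2N}}^2=\sum_{\substack{|\beta|\le 2N,\ 0\le a\le N\\ |\beta|-a\le N}}\|r^a\partial^\beta f\|_{\H}^2 .
\]
The spaces $\H^{2k}$ for real $k\ge0$ are obtained by interpolation. The symmetry
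\begin{equation}\label{scaling}
(r,v)\to(\lambda^{-2}r,\lambda^{-1}v)(\lambda t,\lambda^2x)
\end{equation}
singles out the critical exponent
\[
2k_0=d+1+b .
\]

The phase space $\bfH^{2k}$ of \cite{IT} is defined for $k>k_0$. It consists of the states $(r,v)\in\H^{2k}$ for which $\Omega$ is a Lipschitz domain, and $r$ is Lipschitz and comparable to the distance to $\Gamma$. A sequence of states converges if the $r_n$ are uniformly nondegenerate and converge in the Lipschitz norm, and if for each $\epsilon$ the states are within $\epsilon$, in their own $\H^{2k}$ norms, of a $C^\infty$ convergent sequence. For $d=1$ this means that the endpoints converge, and that the states converge in norm once the intervals are identified affinely. We call a set of states \emph{bounded} if the norms and the above geometric constants are uniformly bounded.

A \emph{solution} is a function in $C([0,T];\bfH^{2k})$ which satisfies \eqref{euler}; it is automatically $C^1$ where $r>0$. \emph{Local well-posedness} means that all data near a given state generate unique solutions on a common time interval, which depend continuously on the data.

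\subsection{The main results}
We first recall the known result. It involves the control parameter
\[
B=\|\nabla v\|_{L^\infty}+\sup_{x,y\in\Omega}\frac{|\nabla r(x)-\nabla r(y)|}{r(x)^{1/2}+r(y)^{1/2}+|x-y|^{1/2}} .
\]

\begin{theoremA}[{\cite[Theorems 2--4]{IT}}]
If $2k>2k_0+1$ then \eqref{euler} is locally well-posed in $\bfH^{2k}$, with a lifespan which is uniform on bounded sets. As long as a solution stays in a bounded subset of $\bfH^{2k_1}$ for some $k_1>k_0$, for each integer $N$ it satisfies
\begin{equation}\label{IT-energy}
\|(r,v)(t)\|_{\H^{2N}}\le Ce^{C\int_0^tB}\|(r,v)(0)\|_{\H^{2N}},
\end{equation}
and it can be continued while $B\in L^1_t$. In particular, smooth data generate solutions which are smooth up to the boundary.
\end{theoremA}

Our main theorem gives the optimal range.

\begin{theorem}[The sharp threshold]\label{t:main}
Let $\kappa>0$, $d\ge1$ and $k>k_0$. The system \eqref{euler} is locally well-posed in $\bfH^{2k}$ if and only if
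\[
d=1\qquad\text{or}\qquad 2k>2k_0+1 .
\]
\end{theorem}

This follows from Theorem~A and the next two results.

\begin{theorem}[Well-posedness down to scaling]\label{t:lwp}
Let $d=1$ and $2k>2k_0=2+\frac1\kappa$. Then \eqref{euler} is locally well-posed in $\bfH^{2k}$. Uniqueness holds in the whole class $C([0,T];\bfH^{2k})$.
\end{theorem}

For the negative result we perturb the velocity of the state $(\bar r_0,0)$, where $\bar r_0=\frac12(1-|x|^2)$ in the unit ball $\mathbb B$. This state generates a global smooth solution.

\begin{theorem}[Ill-posedness]\label{t:ill}
Let $d\ge2$ and $2k_0<2k\le2k_0+1$. For any $\epsilon,T,M>0$ there is $v_0\in C_c^\infty(\mathbb B)$ with $\|(0,v_0)\|_{\H^{2k}}\le\epsilon$, such that no solution on $[0,T]$ with data $(\bar r_0,v_0)$ satisfies
\begin{equation}\label{M-bound}
\sup_{t\in[0,T]}\|(r,v)(t)\|_{\H^{2k}}\le M .
\end{equation}
If $2k=2k_0+1$, then the smooth solution with these data has norm larger than $M$ at some time $t\le T$ within its lifespan.
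\end{theorem}

Taking $\epsilon=T=M^{-1}\to0$, we see that existence and continuous dependence cannot both hold near $(\bar r_0,0)$, whichever uniqueness class is chosen.

\begin{remark}
The data in Theorem~\ref{t:ill} carry vorticity. We make no claim about the optimal threshold within the class of irrotational flows when $d\ge2$.
\end{remark}

\subsection{Historical comments}

\subsubsection{The physical vacuum problem}
Regular solutions were constructed in Lagrangian coordinates by Jang--Masmoudi \cite{JM1,JM2} and Coutand--Shkoller \cite{CS1,CS2}; see also \cite{LM} for the shoreline problem. The low regularity theory of \cite{IT} was extended to relativistic gases in \cite{DIT} and to variable entropy in \cite{LL}. To our knowledge Theorem~A was the best result available in every dimension, and no ill-posedness was known in $\bfH^{2k}$.

The closest work on the optimality of Theorem~A is due to Avadanei \cite{Av1,Av2}, and concerns the linearized irrotational problem for $d\geq2$. He shows that gallery waves force a loss in the Strichartz estimates, and proves estimates with this loss on an affine background. These results do not decide the nonlinear question.

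\subsubsection{The hodograph transform}
The linearization of one dimensional gas dynamics by interchanging dependent and independent variables goes back to Riemann. Carrier and Greenspan \cite{CG} applied it at a shoreline, which is the case $\kappa=1$; see \cite{Ryb} for nonzero initial velocities. We use it as a source of energies whose equivalence with the $\H^{2N}$ norms does not involve $B$. The passage to fractional exponents is by nonlinear interpolation in the manner of Tartar \cite{Tar} and Bona--Scott \cite{BS}; see also \cite{ABITZ}.

\subsubsection{Ill-posedness for incompressible flows}
Ill-posedness of the incompressible Euler equations in the borderline Sobolev space is due to Bourgain and Li \cite{BL}; for norm inflation below it see \cite{Luo}. From \cite{BL}, and its simplifications by Elgindi--Jeong \cite{EJ} and Jeong--Kim \cite{JK}, we borrow the idea of stacking vortices on many scales and arguing by contradiction. Our Proposition~\ref{p:key} plays the role of the key lemma of Kiselev and \v Sver\'ak \cite{KS}. The difference is that a gas with a free boundary has no Biot--Savart law, so the strain can be recovered from the vorticity only after integration in time. We also use Dafermos's relative energy method \cite{Daf}, which was applied to the physical vacuum in \cite{LXZ}.

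\subsection{An outline of the paper}
Section~\ref{s:spaces} collects the facts we need about the spaces $\H^{2k}$. Theorem~\ref{t:lwp} is proved in the next two sections: Section~\ref{s:hodo} contains the energy estimates, the difference bounds and uniqueness, and Section~\ref{s:rough} constructs the rough solutions. Section~\ref{s:rel} contains difference bounds in higher dimension. Theorem~\ref{t:ill} is proved in Section~\ref{s:sub} below the endpoint, by placing a slow incompressible flow in a small ball near the boundary, and in Section~\ref{s:end} at the endpoint.

\section{Function spaces}\label{s:spaces}

From here on we write $s=2k$, $s_0=2k_0$ and $\sigma=s-s_0$. In view of Theorem~A we assume $0<\sigma\le1$. We fix an integer $N$ which is large in terms of $d,\kappa,\sigma$. The $\H^\mu$ norm is denoted by $\|\cdot\|_\mu$, and $L^2_\alpha=L^2(r^\alpha dx)$. The constants in this section are uniform on bounded sets of states. Everything applies also on the interval $I=(0,3)$, with the coordinate $z$ in place of the weight $r$.

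\subsection{Frequency decompositions}
Hardy's inequality gives $\|f\|_{2N}\approx\|f\|_0+\|r^N\nabla^{2N}f\|_0$. On $I$ the first term can be dropped if $f$ vanishes near $z=3$.

As for any Hilbert couple, there is a selfadjoint operator $\Lambda\ge1$ in $\H$ with $\|f\|_\mu=\|\Lambda^\mu f\|_0$ for $0\le\mu\le2N$. For dyadic $\lambda\ge1$ let $f_\lambda=1_{[\lambda,2\lambda)}(\Lambda)f$, and set
\[
|f|_\lambda=\|f\|_0+\lambda^{-2N}\|f\|_{2N},\qquad K_\lambda(f)=\inf_g\big(\|f-g\|_0+\lambda^{-2N}\|g\|_{2N}\big).
\]
Up to a constant, the infimum is attained at $g=f_{<\lambda}$. We have the standard relations
\begin{equation}\label{JK}
|f_\lambda|_\lambda\lesssim\lambda^{-s}\|f\|_s,\qquad
\|f\|_s^2\approx\sum_\lambda\lambda^{2s}K_\lambda(f)^2,\qquad
\Big\|\sum_\lambda g_\lambda\Big\|_s^2\lesssim\sum_\lambda\lambda^{2s}|g_\lambda|_\lambda^2 .
\end{equation}

\begin{lemma}[Bernstein inequalities]\label{l:bern}
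Let $g$ be a component of $f$, and let $\alpha\in\{b-1,b\}$ be the corresponding weight exponent in $\H$. If $a\ge0$, $j+\frac d2<2N$ and $2(j-a)+d+\alpha<2N$, then
\begin{equation}\label{bern-inf}
r^a|\partial^jg|\lesssim\lambda^{j+\frac d2}(r+\lambda^{-2})^{a-\frac j2-\frac d4-\frac\alpha2}|f|_\lambda .
\end{equation}
If $0\le a\le j/2$ and $j-a\le N$, then
\begin{equation}\label{bern-2}
\|r^a\partial^jg\|_{L^2_\alpha}\lesssim\lambda^{2(j-a)}|f|_\lambda .
\end{equation}
\end{lemma}

\begin{proof}
Cover $\Omega$, with bounded overlap, by interior cubes of side about $\lambda^{-1}r^{1/2}$ where $r\gtrsim\lambda^{-2}$, and by boundary boxes of side about $\lambda^{-2}$. Rescale each of them to unit size. On an interior cube the weight is essentially constant, and both bounds are the usual Sobolev inequalities; in \eqref{bern-2} we use $r^{a-j/2}\lesssim\lambda^{j-2a}$.

On a unit boundary box, Hardy's inequality controls $r^{(i-N)_+}\partial^ig$ in $L^2_\alpha$ for all $i\le2N$. This gives \eqref{bern-2}. Sobolev's inequality on Whitney cubes then gives $|\partial^ig|\lesssim r^{N-i-(d+\alpha)/2}$ for $N\le i<2N-\frac d2$. The lower derivatives are obtained by integration in a transversal direction, and \eqref{bern-inf} follows.
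\end{proof}

\begin{corollary}\label{c:point}
On bounded subsets of $\bfH^s$ we have
\begin{equation}\label{point}
\|\nabla r\|_{C^{\sigma/2}}+\|v\|_{L^\infty}\lesssim1,\qquad |\nabla v|\lesssim r^{\frac\sigma4-\frac12}.
\end{equation}
If $\sigma=1$ and $d\ge2$, then also
\begin{equation}\label{point-end}
|\nabla^2v|\lesssim r^{-1},\qquad B\lesssim\log(2+\|(r,v)\|_{2N}).
\end{equation}
\end{corollary}

\begin{proof}
By \eqref{bern-inf}, the dyadic pieces of $(r,v)$ satisfy $|\partial^jr_\lambda|\lesssim\lambda^{2j-2-\sigma}$ and $|\partial^jv_\lambda|\lesssim\lambda^{2j-1-\sigma}$ for $j\le2$. At a given point, for $\lambda>r^{-1/2}$ the bound \eqref{bern-inf} for $\partial^jv_\lambda$ decays geometrically in $\lambda$, provided that $s>j+\frac d2$. Summation gives \eqref{point} and the first bound in \eqref{point-end}. For the second use $|\nabla v_\lambda|\lesssim\min\{1,\lambda^{s-2N}\|(r,v)\|_{2N}\}$.
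\end{proof}

\subsection{Nonlinear interpolation}
For $0<H\le\infty$ let $\cF(\epsilon,H)$ be the convex set of smooth $f$ with $\|f\|_s<\epsilon$ and $\|f\|_{2N}<H$.

\begin{lemma}\label{l:interp}
Suppose that $\Phi:\cF(\epsilon,H)\to\H^{2N}$ satisfies
\begin{equation}\label{two-bounds}
\|\Phi f-\Phi g\|_0\le C\|f-g\|_0,\qquad\|\Phi f\|_{2N}\le C\|f\|_{2N}.
\end{equation}
Then $\|\Phi f\|_s\lesssim C\|f\|_s$, with a constant independent of $H$. If $H=\infty$, then $\Phi$ extends to a continuous map from the $\epsilon$-ball of $\H^s$ into $\H^s$. The continuity is uniform over all maps satisfying \eqref{two-bounds}.
\end{lemma}

\begin{proof}
If $f\in\cF(\epsilon,H)$ then $f_{<\lambda}$ is an $\H^{2N}$ limit of elements of $\cF(\epsilon,H)$. Hence $K_\lambda(\Phi f)\lesssim CK_\lambda(f)$, and the first claim follows from \eqref{JK}. Moreover, for any $\mu\ge1$,
\[
\|\Phi f-\Phi g\|_s^2\lesssim_C\mu^{2s}\|f-g\|_0^2+\sum_{\lambda>\mu}\lambda^{2s}\big(K_\lambda(f)^2+K_\lambda(g)^2\big).
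\]
The last sum tends to zero as $\mu\to\infty$, uniformly on compact subsets of $\H^s$. This gives both the extension and its continuity.
\end{proof}

\section{Energy estimates and uniqueness in one dimension}\label{s:hodo}

Here $d=1$, so that $s_0=2+b$.

\subsection{The hodograph transform}
Near a left endpoint of $\Omega_t$ we have $r_x>0$, so we may use $z=r$ as the space coordinate. Write $x=\xi(t,z)$ and $v=\nu(t,z)$. Then \eqref{euler} becomes
\begin{equation}\label{xinu}
R_1:=\xi_t-\nu-\kappa z\nu_z=0,\qquad R_2:=\xi_z\nu_t+1-\kappa z\nu_z^2=0 .
\end{equation}
The uniformly accelerated gas $\xi=z-t^2/2$, $\nu=-t$ is a solution, which we call the \emph{model solution}. Setting $\xi=z-t^2/2+p$ and $\nu=-t+q$, we obtain
\begin{equation}\label{pq}
p_t=\kappa zq_z+q,\qquad q_t=\frac{p_z+\kappa zq_z^2}{1+p_z}.
\end{equation}

Where $\nu_t<0$ we may also use $u=\nu(t,z)$ as the time coordinate. Define $Y(u,z)$ and $Z(u,z)$ by
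\[
Y(\nu(t,z),z)=t,\qquad Z(\nu(t,z),z)=\xi-t\nu .
\]
For arbitrary $C^1$ functions $(\xi,\nu)$ with $\nu_t<0$, the chain rule gives
\begin{equation}\label{residual}
Z_u+Y+\kappa zY_z=\frac{R_1}{\nu_t},\qquad Z_z+Y_u=\frac{R_2-\nu_zR_1}{\nu_t}.
\end{equation}
Thus solutions of \eqref{xinu} yield solutions of the \emph{linear} system
\begin{equation}\label{lin}
Z_u+Y+\kappa zY_z=0,\qquad Z_z+Y_u=0 .
\end{equation}
The model solution corresponds to $Y=-u$, $Z=z+u^2/2$.

For any solution of \eqref{lin}, the one-form
\[
\mathfrak e=z^{b-1}(Z^2+\kappa zY^2)\,dz-2\kappa z^bZY\,du
\]
is closed. If $(Z,Y)$ is bounded, then the flux of $\mathfrak e$ through $z=0$ vanishes. On a curve $u=u(z)$ with $\sqrt{\kappa z}\,|u'|\le\frac12$, which we call \emph{spacelike}, we have
\begin{equation}\label{coerc}
\int\mathfrak e\approx\|Z\|_{L^2_{b-1}}^2+\|Y\|_{L^2_b}^2 .
\end{equation}
This needs only a bound for $\sqrt z\,u'$, which is at the level of scaling.

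\begin{proposition}[Uniqueness]\label{p:unique}
If two $\bfH^s$ solutions agree at $t=0$ near an endpoint, then they agree in a space-time neighbourhood of that endpoint. Consequently, $\bfH^s$ solutions are determined by their initial data.
\end{proposition}

\begin{proof}
By reflection we may consider a left endpoint. By \eqref{point}, for small $t$ and $z$ both solutions satisfy $\xi_z\approx1$ and $\sqrt{\kappa z}|\nu_z|\le\frac14$, and hence $\nu_t\approx-1$. Their hodograph transforms are bounded, and $C^1$ for $z>0$, in a region $\nu(0,z)-\eta_0\le u\le\nu(0,z)$, $0\le z\le z_0$. The difference of the transforms solves \eqref{lin} and vanishes on the curve $u=\nu(0,z)$.

For small $\eta$, apply Stokes' theorem to the form $\mathfrak e$ of this difference, in the region bounded by the initial curve, the line $z=0$ and the spacelike curve
\[
u=\nu(0,z)-\eta+\tfrac12\sqrt{z/\kappa},\qquad 0\le z\le4\kappa\eta^2 .
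\]
By \eqref{coerc} the difference vanishes on the last curve. Varying $\eta$ gives the first claim.

Away from the endpoints, $C^1$ solutions of the strictly hyperbolic system \eqref{euler} are locally unique. So the set of times up to which two solutions agree is both open and closed.
\end{proof}

\subsection{Multilinear expressions}
Let $f=(p,q)$ be smooth on $\bar I$. We consider monomials
\[
z^a\prod_l\partial^{j_l}p\prod_l\partial^{j_l'}q,\qquad j_l,j_l'\ge1,\quad 2a\in\{0,1,2,\dots\}.
\]
We give $z$ order $-2$, $\partial^jp$ order $2j-2$ and $\partial^jq$ order $2j-1$, and add orders in products. The \emph{excess} of the monomial is $\sum(j_l-1)+\sum(j'_l-1)$. An expression has \emph{type} $(i,e)$ if it is a finite sum of monomials of order $i$ and excess at most $e$, with coefficients which are smooth functions of $(p_z,zq_z^2)$ near the origin.

Suppose that only integer powers of $z$ occur. Then $\partial_z$ maps type $(i,e)$ to type $(i+2,e+1)$. For solutions of \eqref{pq}, $\partial_t$ maps type $(i,e)$ to type $(i+1,e+1)$.

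\begin{lemma}\label{l:tame}
Let $\mathcal M$ have type $(2N-1,2N-1)$, and let $\mathcal M_1$ be its linear part. If $\|f\|_s$ is small, then
\[
\|\mathcal M_1\|_{L^2_b}\lesssim\|f\|_{2N},\qquad\|\mathcal M-\mathcal M_1\|_{L^2_b}\lesssim\|f\|_s\|f\|_{2N}.
\]
\end{lemma}

\begin{proof}
If the excess of a monomial is at most its order, then $2a\le\sum(j_l-1)+\sum j'_l$. So we can distribute the power of $z$ and write the monomial as a product of factors
\[
z^a\partial^jp\quad(0\le2a\le j-1),\qquad z^a\partial^jq\quad(0\le2a\le j),
\]
each of integer order $i\ge j-1$. The bound for $\mathcal M_1$ is \eqref{bern-2} with $\lambda=1$.

Let $\epsilon=\|f\|_s$, and define $\mu\ge1$ by $\|f\|_{2N}=\epsilon\mu^{2N-s}$. Split $f$ into the pieces $f_\lambda$ with $\lambda<\mu$ and a remainder, whose $|\cdot|_\mu$ norm is $O(\epsilon\mu^{-s})$. By Lemma~\ref{l:bern}, a factor $g$ of order $i$ satisfies
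\[
\|g\|_{L^2_b}\lesssim\epsilon\mu^{i+1-s}\quad(s-1<i<2N),\qquad
\|g\|_{L^\infty}\lesssim\epsilon\mu^{(i-\sigma/2)_+}\quad(0\le i<N).
\]
In particular the coefficients are bounded. Every term of $\mathcal M-\mathcal M_1$ has at least two factors, after Taylor expansion of its coefficient if necessary. All factors but the one of highest order have order less than $N$.

If the highest order exceeds $s-1$, we estimate that factor in $L^2_b$ and the others in $L^\infty$. The result is $O(\epsilon^2\mu^{2N-s})$. Otherwise at least $\frac{2N-1}{s-1}$ factors have positive order. Then the product is pointwise bounded by a constant times
\[
\epsilon^2\mu^{2N-1-\frac\sigma2\frac{2N-1}{s-1}}\le\epsilon^2\mu^{2N-s},
\]
as $N$ is large.
\end{proof}

\subsection{Energy and difference bounds}

\begin{proposition}\label{p:energy}
There are $\epsilon_1,C>0$ with the following property. Let $f,g$ be smooth solutions of \eqref{pq} on $[0,t_1]\times\bar I$, $t_1\le1$, which are supported in $z\le2$ and have $\H^s$ norms at most $\epsilon_1$. Then
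\begin{equation}\label{high}
\|f(t)\|_{2N}\le C\|f(0)\|_{2N}.
\end{equation}
If both solutions are bounded by $H$ in $\H^{2N}$, and $\|f(0)-g(0)\|_0$ is small enough depending on $H$, then
\begin{equation}\label{low}
\|f(t)-g(t)\|_0\le C\|f(0)-g(0)\|_0 .
\end{equation}
\end{proposition}

\begin{proof}
Let $(\xi,\nu)$ and $(Z,Y)$ correspond to $f=(p,q)$. We have $|p_z|+\sqrt z|q_z|\lesssim\epsilon_1$. Hence $\nu_t\approx-1$, and the time slices $u=\nu(t,\cdot)$ are spacelike.

\medskip
\emph{a) The energy bound.} The pair $\partial_u^{2N}(Z,Y)$ solves \eqref{lin} and vanishes for $z\ge2$. So the integral $E^{2N}$ of its form $\mathfrak e$ over a time slice is conserved. It suffices to prove that $E^{2N}\approx\|f\|_{2N}^2$.

For smooth $h$ vanishing near $z=3$, integration by parts gives
\[
\|(z\partial+\beta)h\|_{L^2_\alpha}^2=\|z\partial h\|_{L^2_\alpha}^2+\beta(\beta-\alpha-1)\|h\|_{L^2_\alpha}^2 .
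\]
Together with Hardy's inequality, this yields
\begin{equation}\label{hardy}
\|(z\partial+\beta)h\|_{L^2_\alpha}\approx\|z\partial h\|_{L^2_\alpha}\qquad\text{if }\beta\le0\text{ or }\beta\ge\alpha+1 .
\end{equation}

We now work in the coordinates $(t,z)$, where $\partial_u=\nu_t^{-1}\partial_t$, and where the $z$ derivative at fixed $u$ is $\partial_z-\nu_z\partial_u$. Let $W=\partial_u^{2N-1}Y$. The first equation in \eqref{lin} gives
\[
\partial_u^{2N}Z=-\kappa(z\partial_z+b)W+\kappa z\nu_z\partial_uW .
\]
By \eqref{coerc}, \eqref{hardy} and the smallness of $\sqrt z\nu_z$, we obtain
\[
E^{2N}\approx\|\partial_uW\|_{L^2_b}^2+\|\sqrt z\,\partial_zW\|_{L^2_b}^2 .
\]

The function $\partial_uY=-(1+p_z)/(1-\kappa zq_z^2)$ has type $(0,0)$. Therefore $\partial_uW$ and $\sqrt z\partial_zW$ both have type $(2N-1,2N-1)$. The linear part of \eqref{pq} gives $q_t=p_z$ and $q_{tt}=Lq$, where $L=\kappa(z\partial+b+1)\partial$. So the linear parts of these two expressions are
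\[
L^Nq=\kappa^N\prod_{j=1}^N(z\partial+b+j)\,\partial^Nq,\qquad
-\sqrt z\,\partial L^{N-1}\partial p=-\kappa^{N-1}\sqrt z\prod_{j=2}^N(z\partial+b+j)\,\partial^{N+1}p .
\]
We apply \eqref{hardy} repeatedly, with $\alpha=b$ and $\alpha=b+1$ respectively, and recall that $z^i\partial^i=\prod_{j<i}(z\partial-j)$. The $L^2_b$ norms of the two linear parts are then comparable to $\|z^N\partial^{2N}q\|_{L^2_b}$ and $\|z^N\partial^{2N}p\|_{L^2_{b-1}}$. By Lemma~\ref{l:tame} the nonlinear parts are $O(\epsilon_1\|f\|_{2N})$. This proves \eqref{high}.

\medskip
\emph{b) The difference bound.} Let $(P,Q)=g-f$. For the pair $(\xi+\theta P,\nu+\theta Q)$ we have $R_1=0$. The residual $R_2$ is quadratic in $\theta$ and vanishes at $\theta=0,1$, so
\[
R_2=(\theta-\theta^2)h,\qquad h=\kappa zQ_z^2-P_zQ_t .
\]
The derivative at $\theta=0$ of the hodograph transform of this pair is
\[
\dot Z=P-\kappa z\nu_zQ/\nu_t,\qquad\dot Y=-Q/\nu_t .
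\]
Differentiating \eqref{residual} in $\theta$, we see that $(\dot Z,\dot Y)$ solves \eqref{lin} with the source term $h/\nu_t$ in the second equation. Let $E(t)$ be the integral of its form $\mathfrak e$ over a time slice. Then $E\approx\|(P,Q)\|_0^2$ and
\[
E'(t)=2\kappa\int z^b\,\dot Yh\,dz .
\]
By \eqref{pq} we have $|Q_t|\lesssim|P_z|+\sqrt z|Q_z|$. Hence
\[
\|h\|_{L^\infty}\lesssim\|(P,Q)\|_s^2\lesssim_H\|(P,Q)\|_0^{3/2},
\]
by interpolation, since $N\ge2s$. So $|E'|\le C(H)E^{5/4}$. If $E(0)$ is small depending on $H$, this gives $E(t)\le2E(0)$.
\end{proof}

\section{Rough solutions in one dimension}\label{s:rough}

Fix a smooth cutoff $\chi$ which equals $1$ on $[0,\frac12]$ and is supported in $[0,1)$.

\subsection{Perturbations of the model solution}

\begin{proposition}\label{p:model}
There are $\epsilon_0,t_0>0$ such that for $f\in\H^s(I)$ with $\|f\|_s<\epsilon_0$, the system \eqref{pq} with data $\chi f$ has a solution $\Phi_tf\in C([0,t_0];\H^s(I))$. It depends continuously on $f$, and $\|\Phi_tf\|_s\lesssim\|f\|_s$.
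\end{proposition}

\begin{proof}
First let $f$ be smooth. The state $(r,v)$ described by $\chi f$ equals $(x,0)$ for $x\ge1$. We modify it in a fixed way for $x\ge4$, so that it becomes a smooth state on a bounded interval. Theorem~A provides a smooth solution. We use finite speed of propagation, including Proposition~\ref{p:unique} at the right endpoint. It gives $t_0\leq1$, independent of $f$, such that for $t\le t_0$ the solution is the model one for $2\le z\le3$, and is independent of $f$ further to the right. So $\Phi_tf$ is supported in $z\le2$.

Fix $H<\infty$ and let $\cF=\cF(\epsilon_0,H)$. Let $t_1\le t_0$ be maximal such that all data in $\cF$ have smooth solutions with $\|\Phi_tf\|_s\le\epsilon_1$ on $[0,t_1)$. On this interval \eqref{high} holds. We subdivide the segment between two points of $\cF$ into short pieces and apply \eqref{low} to each of them. This gives
\[
\|\Phi_tf-\Phi_tg\|_0\lesssim\|f-g\|_0,\qquad f,g\in\cF,
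\]
with a constant independent of $H$. Lemma~\ref{l:interp} now yields $\|\Phi_tf\|_s\lesssim\epsilon_0$, which is at most $\epsilon_1/2$ if $\epsilon_0$ is small.

By \eqref{high} and \eqref{bern-inf}, the solutions are bounded in $C^j$ up to time $t_1$, with $j$ as large as we wish if $N$ is large. By Theorem~A they all extend for a fixed further time, and they are equicontinuous in time with values in $\H^s$. The same argument shows that $t_1>0$. Hence $t_1=t_0$.

Since $H$ is arbitrary, the maps $\Phi_t$ satisfy \eqref{two-bounds} on $\cF(\epsilon_0,\infty)$, uniformly in $t\le t_0$. By Lemma~\ref{l:interp} they extend continuously to the ball of $\H^s$, uniformly in $t$. Convergence in $\H^s$ implies uniform convergence of $(p,q,p_z,\sqrt zq_z)$, so the limits solve \eqref{pq}.
\end{proof}

\subsection{The change of coordinates}
The passage from $(r,v)$ to $(\xi,\nu)$ and the passage back are given by the same formula. For small $f=(p,q)$ with $p(0)=0$ set
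\[
\xi=z+\chi p,\qquad\nu=\chi q,\qquad\mathcal If=(\xi^{-1}-z,\ \nu\circ\xi^{-1}).
\]

\begin{lemma}\label{l:chart}
The map $\mathcal I$ is continuous from a neighbourhood of $0$ in $\H^s(I)\cap\{p(0)=0\}$ into $\H^s(I)$, and $\|\mathcal If\|_s\lesssim\|f\|_s$.
\end{lemma}

\begin{proof}
We check \eqref{two-bounds}. The maps $\xi$ are uniformly bi-Lipschitz and fix $0$, and $|\nu'|\lesssim z^{-1/2}$. Hence
\[
|\xi_1^{-1}-\xi_2^{-1}|\lesssim|\xi_1-\xi_2|\circ\xi_1^{-1},\qquad
|\nu_1\circ\xi_1^{-1}-\nu_2\circ\xi_2^{-1}|\lesssim|\nu_1-\nu_2|\circ\xi_1^{-1}+z^{-\frac12}|\xi_1^{-1}-\xi_2^{-1}| ,
\]
which gives the Lipschitz bound in $\H$. Changing variables, we see that $\|\mathcal If\|_{2N}$ is controlled by the $L^2_b$ norms of
\[
z^{N-\frac12}(\xi_z^{-1}\partial_z)^{2N}z\qquad\text{and}\qquad z^N(\xi_z^{-1}\partial_z)^{2N}\nu .
\]
Both have type $(2N-1,2N-1)$ in $\chi f$, so Lemma~\ref{l:tame} gives the second bound.

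The proof of Lemma~\ref{l:interp} applies equally to the Hilbert couple $(\H,\H^{2N}\cap\{p(0)=0\})$. It remains to see that its interpolation space is $\H^s\cap\{p(0)=0\}$. One inclusion is clear. For the other, let $p(0)=0$ and
\[
\gamma_\lambda=p_{<\lambda}(0)=-\sum_{\mu\ge\lambda}p_\mu(0).
\]
By \eqref{bern-inf} we have $|p_\mu(0)|\lesssim\mu^b|f_\mu|_\mu$, and therefore $\|\lambda^{s-b}\gamma_\lambda\|_{\ell^2}\lesssim\|f\|_s$. We subtract from $f_{<\lambda}$ the function $(\gamma_\lambda\chi(\lambda^2z),0)$, whose $|\cdot|_\lambda$ norm is $O(\lambda^{-b}|\gamma_\lambda|)$. The result satisfies the constraint, and gives the required bound for the $K$-functional of the new couple.
\end{proof}

\subsection{Proof of Theorem~\ref{t:lwp}}
Uniqueness is Proposition~\ref{p:unique}. Let $(r_0,v_0)\in\bfH^s$. The equations are invariant under translations, Galilean boosts and dilations of $(t,x)$. So we may assume that the left endpoint is $0$, with $v_0(0)=0$ and $r_0'(0)=1$. We claim that the rescaled perturbation
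\[
f^\mu=\big(\mu^2r_0(\mu^{-2}x)-x,\ \mu v_0(\mu^{-2}x)\big)
\]
tends to zero in $\H^s(I)$ as $\mu\to\infty$ dyadically.

Indeed, $f^\mu$ is the sum of the rescaled dyadic pieces of $(r_0,v_0)$, each minus its Taylor polynomial at $0$, of degree one for $r_0$ and degree zero for $v_0$. By \eqref{bern-inf}, a term with $\lambda\le\mu$ is $O(\lambda^{1-\sigma}\mu^{-1})$ in $C^j(\bar I)$ for $j\le s+2$. For $\lambda>\mu$, rescaling turns a $|\cdot|_\lambda$ bound into a $|\cdot|_{\lambda/\mu}$ bound with a factor $\mu^{s_0}$. By \eqref{JK} these pieces add up to $O(\mu^{-\sigma})$ in $\H^s$, and by \eqref{bern-inf} so do their Taylor polynomials. Thus $\|f^\mu\|_s\lesssim\mu^{-\sigma}\log\mu$.

Fix a large $\mu$. For nearby data we use the same boost, dilation and $\mu$, and translate their own endpoint to $0$. Then $f^\mu$ stays small and depends continuously on the data. Proposition~\ref{p:model} gives a solution $(p,q)(t)=\Phi_t\mathcal If^\mu$. Its free boundary is at $p(t,0)-t^2/2$. Applying Lemma~\ref{l:chart} to $(p-p(t,0),q)$ returns us to the Eulerian variables. After undoing the symmetries, we have a solution of \eqref{euler} near the left endpoint, which attains the given data there and is continuous in $\H^s$ with respect to both time and data. The right endpoint is treated by reflection.

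Away from the endpoints the $\H^s$ norm is the $H^s$ norm, and the system is symmetrizable hyperbolic. Since $s>\frac32$, Kato's theorem \cite{Kato} gives existence and continuous dependence in $H^s$ there, after we extend the data to $\R$ with $r$ bounded away from zero. We take the three regions to overlap. By finite speed of propagation the three solutions agree on slightly smaller overlaps, for a time which is uniform for nearby data. They patch together to the desired solution. \qed

\section{Difference bounds in higher dimension}\label{s:rel}

From now on $d\ge2$, and $r$ and $\rho=r^b$ are extended by zero outside $\Omega_t$.

\subsection{The relative energy}
Let $(R,V)$ be smooth on $[0,T]\times\R^d$, with $R_+$ compactly supported. We allow $R$ to be negative. Set
\[
F=V_t+V\cdot\nabla V+\nabla R,\qquad G=R_t+V\cdot\nabla R+\kappa R\,\nabla\cdot V,
\]
and
\[
\cE=\int_{\R^d}\tfrac12\rho|v-V|^2+\Pi\,dx,\qquad\Pi=\frac{r^{1+b}}{1+\kappa}-\rho R+\frac{R_+^{1+b}}{1+b}.
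\]
By Young's inequality, $\Pi\ge\rho R_-\ge0$, and $\Pi=0$ only if $r=R_+$.

\begin{lemma}\label{l:rel}
For any $\bfH^s$ solution $(r,v)$ we have
\begin{equation}\label{rel}
\cE'\lesssim\|\nabla V\|_{L^\infty}\cE+\int\rho|v-V||F|+|\rho-R_+^b||G|\,dx .
\end{equation}
\end{lemma}

\begin{proof}
The conservation laws of mass, momentum and energy hold classically in $\{r>0\}$, with pressure $r^{1+b}/(1+b)$. Multiply them by a cutoff to $\{r\gtrsim\eta\}$. By \eqref{point} we have $|D_tr|\lesssim r^{1/2}$, so the errors are $O(\eta^{b-1/2})$ on a set of measure $O(\eta)$. Hence the conservation laws hold in all of $\R^d$.

Thus $\int\frac12\rho|v|^2+\frac{r^{1+b}}{1+\kappa}\,dx$ is constant. We test the momentum equation with $-V$ and the mass equation with $\frac12|V|^2-R$, and add the identity
\[
\frac d{dt}\int\frac{R_+^{1+b}}{1+b}\,dx=\int R_+^bG-\kappa\frac{R_+^{1+b}}{1+b}\nabla\cdot V\,dx .
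\]
The outcome is
\[
\cE'=-\int\rho(v-V)\cdot\big((v-V)\cdot\nabla V+F\big)+\kappa\Pi\,\nabla\cdot V+(\rho-R_+^b)G\,dx .\qedhere
\]
\end{proof}

\begin{corollary}\label{c:ws}
An $\bfH^s$ solution with smooth data coincides with the smooth solution as long as both exist.
\end{corollary}

\begin{proof}
Let $(R,V)$ be a smooth extension of the smooth solution, with $-R$ comparable to the distance to the gas in the exterior. On bounded sets $|F|+|G|\lesssim R_-$. Since $\Pi\ge\rho R_-$, the bound \eqref{rel} gives $\cE'\lesssim\cE$.
\end{proof}

\subsection{The geometry of bounded solutions}

\begin{lemma}\label{l:geom}
Let $c>0$ be a small constant. Suppose that a solution with $r(0)=\bar r_0$ satisfies \eqref{M-bound}, and that $T$ is small depending on $M$. Then on $[0,T]$
\begin{equation}\label{geom}
\|r-(\bar r_0)_+\|_{L^\infty(\R^d)}+\|\nabla r-\nabla\bar r_0\|_{L^\infty(\Omega_t)}\le c .
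\end{equation}
In particular, the solution stays in a bounded subset of $\bfH^s$ which depends only on $M$.
\end{lemma}

\begin{proof}
While \eqref{geom} holds, $\Omega_t$ is a small $C^1$ perturbation of $\mathbb B$ and $r$ is uniformly nondegenerate. So \eqref{point} applies, and \eqref{euler} gives $|r_t|\lesssim_M1$. Hence $r-\bar r_0$ is $O_M(t)$ in $L^\infty(\Omega_t)$ and $O_M(1)$ in $C^{1,\sigma/2}(\Omega_t)$. By interpolation the left side of \eqref{geom} is $O_M(t^{\sigma/(2+\sigma)})$, and a continuity argument concludes the proof.
\end{proof}

In proving Theorem~\ref{t:ill} we are free to decrease $T$, so we assume that this lemma applies. It also suffices to find data of size $O(\epsilon)$.

\section{Ill-posedness below the endpoint}\label{s:sub}

Here $0<\sigma<1$. The state $(\bar r_0,0)$ generates the affine solution (see \cite{Sid})
\[
\bar r=\tfrac12h^{-d\kappa}(1-h^{-2}|x|^2),\qquad\bar v=\frac{h'}hx,\qquad h''=h^{-d\kappa-1},\quad h(0)=1,\quad h'(0)=0 .
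\]
These formulas solve \eqref{euler} on all of $\R^d$.

We use a theorem of Denisov \cite[Theorem 1.1]{Den}: there is a smooth, mean zero solution $U(\tau)=\nabla^\perp\psi(\tau)$ of the incompressible Euler equations on $\mathbb T^2$ for which $\|\nabla\operatorname{curl}U(\tau)\|_{L^\infty}$ is unbounded as $\tau\to\infty$. Let $P$ be its pressure. As $s>3$, the $\dot H^s$ norm of $U(\tau)$ is unbounded. So for any $K$ there are a time $\tau_*$ and a mean zero, vector valued trigonometric polynomial $\Xi$ with
\begin{equation}\label{K}
\|\Xi\|_{\dot H^{-s}(\mathbb T^2)}=1,\qquad\frac1{|\mathbb T^2|}\int_{\mathbb T^2}U(\tau_*)\cdot\Xi\ge K .
\end{equation}
We regard all of these as periodic functions on $\R^d$ which depend only on the first two variables, the remaining vector components being zero.

\subsection{The approximate solution}
Let $\delta\to0$, with the other parameters fixed, and put
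\[
\theta=\delta^{\frac{1-\sigma}{2s}},\qquad X=\delta^{-1}\big(x/h(t)-(1-2\delta)e_1\big),\qquad\tau=\epsilon t/\theta .
\]
We consider times up to $t_*=\theta\tau_*/\epsilon$, which tends to zero. The ball $\mathbb B_\delta=\{|X|\le1\}$ moves with $\bar v$. In it, $h^{d\kappa}\bar r/\delta$ is a uniformly smooth function of $X$ alone, bounded above and below. Let $\chi=\chi(X)$ be a smooth cutoff with values in $[0,1]$, supported in $|X|<1$ and equal to $1$ for $|X|\le\frac12$. Define
\[
W=\epsilon\delta\theta\,\bar r^{-b}\,\nabla_X^\perp\big[\bar r^b\chi\,\psi(\chi\tau,X/\theta)\big],\qquad
\pi=\epsilon^2\delta^2\chi^2P(\chi\tau,X/\theta),
\]
and $(R,V)=(\bar r+\pi,\bar v+W)$. Then
\begin{equation}\label{W}
\nabla\cdot(\bar r^bW)=0,\qquad W=\epsilon\delta\big(\chi U(\chi\tau,X/\theta)+\theta U_1(\tau,X,X/\theta)\big),
\end{equation}
where $U_1$ is bounded together with all its derivatives.

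The residuals are supported in $\mathbb B_\delta$, and are given by
\[
F=(\partial_t+\bar v\cdot\nabla)W+W\cdot\nabla W+\nabla\pi+W\cdot\nabla\bar v,\qquad
G=(\partial_t+V\cdot\nabla)\pi+\kappa\pi\nabla\cdot V .
\]
In $G$, the terms $W\cdot\nabla\bar r+\kappa\bar r\nabla\cdot W$ have cancelled by \eqref{W}. The operator $\partial_t+\bar v\cdot\nabla$ is the time derivative at fixed $X$, and $h=1+O(\theta^2)$. So the leading part of $F$ is $\epsilon^2\delta\theta^{-1}\chi^2(U_\tau+U\cdot\nabla U+\nabla P)=0$. With constants which depend on $\epsilon$ and $\tau_*$, we obtain
\begin{equation}\label{res}
|F|\lesssim\delta,\qquad|G|\lesssim\delta^2\theta^{-1},\qquad|\nabla V|\lesssim\theta^{-1}.
\end{equation}

We take $v_0=W(0)$. Interpolating between $\H$ and $\H^{2N}$, we get
\[
\|(0,v_0)\|_s\lesssim\epsilon\delta\cdot\delta^{\frac{b+d}2}(\delta^{-\frac12}\theta^{-1})^s=\epsilon ,
\]
with a constant which depends on $U(0)$ but not on $K$.

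\subsection{Comparison with the exact solution}
Suppose that $(r,v)$ has data $(\bar r_0,v_0)$ and satisfies \eqref{M-bound}. In $\mathbb B_\delta$ we have $R\approx\delta$. Hence $\Pi\approx\delta^{b-1}(r-R)^2$ if $r\lesssim\delta$, and $\Pi\approx r^{1+b}$ if $r\gg\delta$. This gives
\[
|\rho-R^b|\lesssim\delta^{\frac{b-1}2}\Pi^{\frac12}+\delta^{-1}\Pi .
\]
Write $\cE=\delta^{2+b+d}y$. While $y\le1$, it follows that
\[
\int_{\mathbb B_\delta}|\rho-R^b|\,dx\lesssim\delta^{b+d+\frac12},\qquad\int_{\mathbb B_\delta}\rho\,dx\lesssim\delta^{b+d}.
\]
So \eqref{rel} and \eqref{res} yield
\[
y'\lesssim\theta^{-1}y+1+\theta^{-1}\delta^{\frac12},\qquad y(0)\lesssim\delta .
\]
Since $t_*=O(\theta)$, we conclude that $y(t_*)\to0$.

Now fix $t=t_*$. The functions $(r-R)/\delta$ are uniformly Lipschitz in $X$, and tend to zero in measure on $|X|\le1$. Therefore $r\approx\delta$ in $\mathbb B_\delta$, and
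\begin{equation}\label{close}
\big\|(\epsilon\delta)^{-1}(v-\bar v)-U(\tau_*,X/\theta)\big\|_{L^2_X(|X|<\frac12)}\to0 .
\end{equation}

Fix $\varphi\in C_c^\infty(|X|<\frac12)$ with integral $1$, and let $\varphi_\theta=\varphi(X)\Xi(X/\theta)$. Its pairing with a bounded polynomial of bounded degree is $O(\theta^\infty)$, and in particular $o(\delta)$. So \eqref{K} and \eqref{close} give
\begin{equation}\label{lower}
\int v\cdot\varphi_\theta\,dX\ge\epsilon\delta(K-o(1)).
\end{equation}

On the other hand, let $v^\sharp$ be $v$ minus its $L^2(|X|<1)$ projection on the polynomials of degree less than $2N$. This projection is bounded, by \eqref{point}. The map $v\mapsto v^\sharp$ sends $\H$ to $L^2_X$ with norm $O(\delta^{-(b+d)/2})$. By Poincar\'e's inequality it sends $\H^{2N}$ to $H^{2N}_X$ with norm $O(\delta^{N-(b+d)/2})$. By interpolation,
\[
\|v^\sharp\|_{H^s_X(|X|<1)}\lesssim_M\delta^{\frac{1+\sigma}2}.
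\]
Taking Fourier transforms, we also find $\theta^{-s}\|\varphi_\theta\|_{H^{-s}}\to C\|\varphi\|_{L^2}$, with $C$ independent of $\Xi$. As $\delta^{(1+\sigma)/2}\theta^s=\delta$, the left side of \eqref{lower} is at most $(C(M)+o(1))\delta$.

This is a contradiction if $K>C(M)/\epsilon$ and $\delta$ is small. Theorem~\ref{t:ill} is proved for $\sigma<1$.

\section{Ill-posedness at the endpoint}\label{s:end}

Here $\sigma=1$. Suppose that the smooth solution with data $(\bar r_0,v_0)$ has $\H^s$ norm at most $M$ at all times $t\le T$ in its lifespan. By \eqref{IT-energy}, \eqref{point-end} and Gronwall's inequality, the logarithm of its $\H^{2N}$ norm stays bounded. So it exists on all of $[0,T]$. In view of Corollary~\ref{c:ws}, it suffices to find data for which a smooth solution satisfying \eqref{M-bound} cannot exist.

Implicit constants may now depend on $M$, but not on $v_0$. We write
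\[
m=d-1,\qquad n=1+b,\qquad D=m+n,\qquad x=(x',z),\qquad\varrho=|x'| .
\]

\subsection{Axisymmetric flows}
Our data will be equivariant under the action of $O(d-1)$ on $x'$. By uniqueness, so is the solution. We move the origin to the boundary particle which starts at $-e_d$, and denote by $w$ the velocity relative to it. Then $w(t,0)=0$, and the continuity equation keeps its form.

The vorticity $\omega=\partial_zw_\varrho-\partial_\varrho w_z$ vanishes on the axis. Both $\omega$ and $\rho\varrho^{m-1}$ satisfy the equation
\[
\partial_tf+\partial_\varrho(w_\varrho f)+\partial_z(w_zf)=0 .
\]
Hence the flow transports the measure $\omega\,d\varrho\,dz$, and $\omega/(r^b\varrho^{m-1})$ is constant along particle paths.

By symmetry and \eqref{geom}, we have $\nabla r(t,0)=g(t)e_d$ with $g\approx1$. By \eqref{point}, we have $\nabla r=ge_d+O(|x|^{1/2})$. Thus there is a small power of four $R_0=R_0(M)$ such that, for $|x|\le20R_0$, the domain is given by $z>\gamma(t,x')$ with
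\[
|\gamma|\lesssim\varrho^{3/2},\qquad|\nabla\gamma|\lesssim\varrho^{1/2}.
\]
The volume preserving map $\Theta(x)=x+\gamma(t,x')e_d$ flattens the boundary, and
\begin{equation}\label{flat}
r\circ\Theta=g\,z\,(1+O(|x|^{1/2})).
\end{equation}

For dyadic $R\le R_0$ we define the strain at scale $R$, and its time integrals, by
\[
S_R=\nabla w(t,Re_d)=\operatorname{diag}(-\alpha_R,\dots,-\alpha_R,\beta_R),\qquad\cA_R=\int_0^t\alpha_R,\qquad\cB_R=\int_0^t\beta_R .
\]
We integrate the bound $|\nabla^2w|\lesssim r^{-1}$ along vertical and horizontal segments. In $\Omega_t\cap\{|x|\le10R_0\}$ this gives
\begin{equation}\label{zyg}
|\nabla w|\lesssim|\log r|,\qquad|w(x)-S_Rx|\lesssim_CR\quad\text{for }|x|\le CR .
\end{equation}

On average in time, the strain preserves the weighted volume $z^b\,dx$.

\begin{lemma}\label{l:anel}
We have $n\cB_R=m\cA_R+O(1)$. The function $g_R=r(t,Re_d)/R$ satisfies $g_R=g+O(R^{1/2})$ and $|g_R'|\lesssim|\log R|$.
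\end{lemma}

\begin{proof}
At $Re_d$ we have $\partial_zr=g_R(1+O(R^{1/2}))$ and $w_z=\beta_RR+O(R)$. So the continuity equation at this point reads
\[
(\log g_R)'=-(1+\kappa)\beta_R+\kappa m\alpha_R+O(1).
\]
Now use \eqref{zyg} and integrate in time, noting that $1+\kappa=\kappa n$ and $g_R\approx1$.
\end{proof}

\subsection{The strain and the vorticity}
Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Set $\chi_R=\chi(|x|/R)$ and
\[
\Psi=\frac{\varrho^mz^n}{|x|^{D+2}} .
\]
Double integrals are taken over the quadrant $\varrho,z>0$, with respect to $d\varrho\,dz$.

\begin{proposition}\label{p:key}
There is $c_*=c_*(d,\kappa)>0$ such that, uniformly in $R\le R_0$ and $t\le T$,
\begin{equation}\label{key}
c_*\cA_R(t)=\int_0^t\iint(\chi_R-\chi_{R_0})\,\Psi\cdot(\omega\circ\Theta)\,dt'+O(1).
\end{equation}
\end{proposition}

\begin{proof}
Let $\tilde w=w\circ\Theta$ and $\tilde\omega=\partial_z\tilde w_\varrho-\partial_\varrho\tilde w_z$. Then $|\tilde\omega-\omega\circ\Theta|\lesssim|x|^{1/2}|\log z|$, while $\Psi\le|x|^{-2}$. So we may replace $\omega\circ\Theta$ by $\tilde\omega$ in \eqref{key}. Put
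\[
\mu=\varrho^{m-1}z^{n-1},\qquad\psi=\frac{mz^2-n\varrho^2}{D|x|^{D+2}} .
\]
A direct computation gives $\Psi_z=\mu\psi_\varrho$ and $\Psi_\varrho=-\mu\psi_z$. Since $\Psi$ vanishes on both axes, integration by parts with $\phi=\chi_R-\chi_{R_0}$ yields
\begin{equation}\label{ibp}
\iint\phi\Psi\tilde\omega=-\iint\mu\,\tilde w\cdot\nabla(\phi\psi)+\iint\Big(\mu\psi\,\tilde w\cdot\nabla\phi+\Psi(\tilde w_z\phi_\varrho-\tilde w_\varrho\phi_z)\Big).
\end{equation}

\medskip
\emph{a) The last integral.} The contribution of $\chi_{R_0}$ is $O(1)$. In the contribution of $\chi_R$ we may replace $\tilde w$ by $(-\alpha_R\varrho,\beta_Rz)$, with an $O(1)$ error, by \eqref{zyg}. The result is a linear combination of $\alpha_R$ and $\beta_R$, with coefficients independent of $R$. We integrate it in time and use $\cB_R=\frac mn\cA_R+O(1)$. This gives $c_*\cA_R+O(1)$, where
\[
c_*=\frac1n\iint\frac{\chi'(|x|)\,\mu}{|x|^{D+3}}\Big(\frac{(mz^2-n\varrho^2)^2}D+D\varrho^2z^2\Big)>0 .
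\]

\medskip
\emph{b) The first integral on the right.} This is the contribution of the sound waves, and we show that it is nearly a time derivative. Write $\phi$ as the sum of the functions $\phi_\ell=\chi_\ell-\chi_{2\ell}$ over dyadic $R\le\ell<R_0$, and let
\[
Q_\ell(t)=\int_{\R^d}\rho\,\phi_\ell\psi\,dx,\qquad\text{so that}\qquad Q_\ell'=\int_{\R^d}\rho\,w\cdot\nabla(\phi_\ell\psi)\,dx .
\]
We change variables by $\Theta$, which moves points by $O(\ell^{3/2})$, and use \eqref{flat} and \eqref{zyg}. The measure $z^b\,dx$ becomes $c_d\,\mu\,d\varrho\,dz$. With respect to $\mu$, the averages of $\varrho^2$ and $z^2$ on the unit quarter circle are $m/D$ and $n/D$. Hence $\iint\mu\phi_\ell\psi=0$, and we obtain
\[
Q_\ell=O(\ell^{1/2}),\qquad Q_\ell'=c_d\,g_\ell^b\iint\mu\,\tilde w\cdot\nabla(\phi_\ell\psi)+O(\ell^{1/2}|\log\ell|).
\]
Divide the second relation by $g_\ell^b$ and integrate by parts in time, using Lemma~\ref{l:anel}. This gives
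\[
\int_0^t\iint\mu\,\tilde w\cdot\nabla(\phi_\ell\psi)\,dt'=O(\ell^{1/2}|\log\ell|).
\]
The sum over $\ell$ is $O(1)$, and \eqref{key} follows.
\end{proof}

\subsection{The initial data}
Let $\zeta$ be smooth, nonincreasing, constant near $0$ and supported in $[0,1)$, with $\zeta'(\frac12)=-1$. For a large integer $J$ we take $R_j=4^{-j}R_0$ and
\[
v_0=\sum_{j=1}^Ja_jR_j\,\zeta\big(|x/R_j-2e_d|\big)e_d,\qquad a_j=\epsilon J^{-\frac12}\quad(j<J),\qquad a_J=\epsilon .
\]
We recall that the origin is now on the boundary. The $j$-th term is supported at distance about $R_j$ from the boundary. For $\lambda=R_j^{-1/2}$ its $|\cdot|_\lambda$ norm is $O(a_j\lambda^{-D-2})$, and $D+2=s$. So \eqref{JK} gives $\|(0,v_0)\|_s\le C\epsilon$, with $C$ independent of $M$ and $J$.

The initial vorticity $-\partial_\varrho(v_0)_z$ is nonnegative, so $\omega\ge0$ at all times. Then \eqref{key} shows that, for some $C_1=C_1(M)$,
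\begin{equation}\label{mono}
-C_1\le\cA_{R_j}(t)\le\cA_{R_J}(t)+C_1,\qquad1\le j\le J .
\end{equation}

The vortices follow the strain at their own scale. Let
\[
E_j=\{R_j/4\le\varrho\le R_j,\ R_j\le z\le3R_j\}.
\]

\begin{lemma}\label{l:traj}
For each $L\ge1$ there are $T_L>0$ and $j_L$ with the following property. Let $j\ge j_L$ and $t\le T_L$, and suppose that $|\cA_{R_j}|\le L$ on $[0,t]$. Then on $[0,t]$, every particle starting in $E_j$ satisfies
\[
\varrho\approx e^{-\cA_{R_j}}R_j,\qquad r\approx z-\gamma\approx z\approx e^{\frac mn\cA_{R_j}}R_j ,
\]
with constants independent of $L$.
\end{lemma}

\begin{proof}
Let $R=R_j$. By Lemma~\ref{l:anel} we have $|\cB_R|\lesssim L$. As long as $|x|\lesssim_LR$, the bound \eqref{zyg} gives $\dot\varrho=-\alpha_R\varrho+O_L(R)$ and $\dot z=\beta_Rz+O_L(R)$. Therefore
\[
e^{\cA_R}\varrho=\varrho(0)+O_L(tR),\qquad e^{-\cB_R}z=z(0)+O_L(tR).
\]
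For small $T_L$ the errors are negligible, which also justifies the assumption on $|x|$ by continuity. Finally, $|\gamma|\lesssim_LR^{3/2}\ll z$ if $j_L$ is large.
\end{proof}

\subsection{Proof of Theorem~\ref{t:ill} at the endpoint}
We will choose $L\ge C_1$ depending on $M$ and $\epsilon$. Then we decrease $T$ so that Lemma~\ref{l:traj} applies with both $L$ and $L+C_1$. Finally we take $J$ large.

\medskip
\emph{a) The smallest vortex limits the strain.} Suppose that $\cA_{R_J}$ reaches the value $L$ for the first time at $t\le T$. Follow the particle which starts at $(\varrho,z)=(R_J/2,2R_J)$, where $\omega=\epsilon$. By Lemma~\ref{l:traj}, at time $t$ it has $\varrho\approx e^{-L}R_J$ and $r\approx z\approx e^{mL/n}R_J$. The conservation of $\omega/(r^b\varrho^{m-1})$ gives
\[
\omega\approx\epsilon\,e^{L(\frac{mb}n-m+1)}=\epsilon\,e^{L(1-\frac mn)} .
\]
On the other hand, $\omega$ vanishes on the axis. On the horizontal segment from the axis to the particle we have $|\nabla\omega|\lesssim r^{-1}\approx z^{-1}$. Hence
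\[
\omega\lesssim\varrho/z\approx e^{-L(1+\frac mn)} .
\]
Thus $\epsilon e^{2L}\le C(M)$. We fix $L$ so large that this fails. Then $\cA_{R_J}\le L$ on $[0,T]$, and by \eqref{mono} we have $|\cA_{R_j}|\le L+C_1$ for all $j$.

\medskip
\emph{b) The other vortices create a large strain.} Now Lemma~\ref{l:traj} applies on all of $[0,T]$. For all but $O_L(1)$ values of $j$, the particles starting in $E_j$ remain, after flattening, in the region where
\[
\chi_{R_J}-\chi_{R_0}=1\qquad\text{and}\qquad\Psi\gtrsim_LR_j^{-2}.
\]
They carry the conserved circulation $\iint_{E_j}\omega(0)\approx a_jR_j^2$. These sets of particles are disjoint, and $\omega\ge0$ everywhere. So \eqref{key} gives
\[
c_*L\ge c_*\cA_{R_J}(T)\ge c(L,M)\,T\,\epsilon J^{-\frac12}\big(J-C(L,M)\big)-C(M),
\]
with $c(L,M)>0$. This is false for large $J$. The proof of Theorem~\ref{t:ill}, and with it that of Theorem~\ref{t:main}, is complete. \qed

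\end{document}
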